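\documentclass[12pt,reqno]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem{CThm}{Classical Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Prop}{Proposition}
\newtheorem{Cor}{Corollary}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\newtheorem{Rem}{Remark}

\DeclareMathOperator{\ord}{ord}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\M}{\mathcal M}

\title[Partition numbers modulo 3 and modular forms with poles]
{Non-divisibility of partition numbers by 3\\
and of coefficients of modular forms with poles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11P83, 11F33; secondary 11F37}
\keywords{Partition function, weakly holomorphic modular forms,
half-integral weight, congruences, Sturm bound}

\begin{document}

\begin{abstract}
In 2018, Bella\"iche, Green and Soundararajan proved that a weakly holomorphic
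modular form of half-integral weight which is non-zero modulo an odd prime $\ell$
has $\gg\sqrt X/\log\log X$ non-zero coefficients modulo $\ell$ up to $X$.
For the partition function $p(n)$ modulo $3$, the exponent $1/2$ has not been
improved since. We obtain the lower bound $X^{8/13}/\log X$ for every such form
that still has a pole after reduction modulo $\ell$. It follows that every
arithmetic progression contains $\gg X^{8/13}/\log X$ integers $n\le X$ with
$3\nmid p(n)$, and likewise with $p(n)$ avoiding either of the other two classes
modulo $3$. The proof rests on a Sturm-type inequality, which we apply to the part
of the form supported on one residue class modulo $p^2\ell^{\mu}$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and historical background}
A series $f=\sum_{n\gg-\infty}\widehat f(n)q^n$ with integer coefficients is called
\emph{lacunary modulo a prime $\ell$} if the counting function
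\[
S_f(X)=\#\{1\le n\le X:\widehat f(n)\not\equiv0 \pmod \ell\}
\]
is $o(X)$. (Here $q=e(z)=e^{2\pi iz}$, with $z$ in the upper half-plane
$\mathbb H$.) The size of $S_f(X)$ for a modular form $f$ is the subject of a number
of papers, among them \cite{BGS,BS,BO,OS,Serre76}.

Holomorphic forms of integral weight are well understood. Serre \cite{Serre76}
proved that they are lacunary, and Bella\"iche and Soundararajan \cite{BS} found an
asymptotic formula for $S_f(X)$ when $\ell$ is odd. Both results depend on Galois
representations. If the weight is half-integral, or if poles are allowed at the
cusps, this tool no longer describes the coefficients, and much less is known. The
general result is as follows.

\begin{CThm}[{Bella\"iche, Green and Soundararajan \cite[Theorem 1]{BGS}}]
\label{CT:BGS}
Let $\ell$ be an odd prime and $f\not\equiv0\pmod\ell$ a weakly holomorphic modular
form of half-integral weight on $\Gamma_1(N)$. Then
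\[
S_f(X)\gg\frac{\sqrt X}{\log\log X}.
\]
\end{CThm}

The series $\theta=\sum_{n\in\Z}q^{n^2}$ shows that the exponent $1/2$ cannot be
raised without a further hypothesis. However, it is suggested in \cite{BGS} that
$S_f(X)\gg X$ might hold for every such $f$ that is not congruent to a one-variable
theta series. Our concern is the problem of passing the exponent $1/2$ for forms
with poles.

\subsection{The partition function}
The main example is the form of weight $-1/2$
\begin{equation}\label{eq:eta}
\frac1{\eta(24z)}=\sum_{n\ge0}p(n)q^{24n-1},
\end{equation}
where $\eta$ is the Dedekind eta function and $p(n)$ the number of partitions of
$n$. For $\ell\ge5$, the terms of \eqref{eq:eta} with
$\bigl(\frac{1-24n}{\ell}\bigr)\ne1$ can be studied through congruences with
holomorphic forms, as in the work of Ono \cite{Ono} and of Ahlgren and Ono
\cite{AO}. The remaining terms lie in the square class of the pole and are not
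reached in this way. For $\ell=2$ and $\ell=3$ all terms are of the second kind.

\subsubsection{The prime $2$}
For many years, the known lower bounds for the number of odd values and the number
of even values of $p(n)$ were of size $X^{1/2+o(1)}$. Recently Wang \cite{Wang1}
obtained the exponent $3/4$ for both, and in \cite{Wang2} he improved it to $4/5$.
His proofs use the fact that \eqref{eq:eta} is congruent modulo $2$ to a modular
function of weight zero. Every Hecke operator $T_p$ with $p>3$ is then available,
and it gives access to the coefficients at multiples of $p$.

\subsubsection{The prime $3$}
Modulo an odd prime one has only the operators $T(p^2)$, which reach the much thinner
set of multiples of $p^2$. The values of $p(n)$ are expected to be equidistributed
modulo $3$, see \cite{AO2}. Ahlgren \cite{Ahlgren} bounded the number of $n\le X$
with $3\nmid p(n)$ from below by $\sqrt X$ over a power of $\log X$. To our
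knowledge, Classical Theorem \ref{CT:BGS} is the best bound in the literature.

As for arithmetic progressions, Radu \cite{Radu} proved that none of them consists
entirely of integers $n$ with $3\mid p(n)$. For moduli that are powers of $3$, see
also Boylan \cite{Boylan}, and Smith and Ye \cite{SY}.

\subsection{Statement of results}
From now on $\ell$ is an odd prime, $k\in\frac12+\Z$, and $v$ is a fixed valuation
of $\overline\Q\subset\mathbb C$ with $v(\ell)=1$. We allow algebraic coefficients,
in which case $S_f(X)$ counts the $1\le n\le X$ with $v(\widehat f(n))=0$. The
entries of a matrix $\gamma$ are always called
$\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$. For $h$ of weight $k$
and $\gamma\in\SL_2(\Q)$ we write
\[
(h|\gamma)(z)=(cz+d)^{-k}h(\gamma z),
\]
using the principal branch, and similarly in integral weight.

\begin{Def}
For $8\mid N$, let $\M_k(N)$ be the set of holomorphic functions $f$ on $\mathbb H$
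such that $f/\theta^{2k}$ is invariant under $\Gamma_1(N)$ and meromorphic at the
cusps, and such that the $\widehat f(n)$ lie in a number field and satisfy
$v(\widehat f(n))\ge0$.
\end{Def}

The condition $8\mid N$ is no restriction, and $N$ may be divisible by $\ell$.

\begin{Def}\label{Def:pole}
Let $f\in\M_k(N)$ and $\ell^\alpha\,\|\,N$. We say that $f$ \emph{has a pole modulo
$\ell$} if, for some $\gamma\in\Gamma_0(\ell^\alpha)$, the expansion of $f|\gamma$
contains a negative power of $q$ whose coefficient has valuation $0$.
\end{Def}

In particular, $f$ has a pole modulo $\ell$ as soon as $v(\widehat f(n))=0$ for one
$n<0$.

\begin{Thm}\label{Thm:main}
If $f\in\M_k(N)$ has a pole modulo the odd prime $\ell$, then, for all large $X$,
\[
S_f(X)\gg_{f,v}\frac{X^{8/13}}{\log X}.
\]
\end{Thm}

Since the pole need not lie at infinity, we can also treat arithmetic progressions.

\begin{Thm}\label{Thm:partition}
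Let $t\ge1$, $n_0$ and $r$ be integers. Then, for all large $X$,
\[
\#\{n\le X: n\equiv n_0 \ (\mathrm{mod}\ t),\ p(n)\not\equiv r\ (\mathrm{mod}\ 3)\}
\gg_t\frac{X^{8/13}}{\log X}.
\]
The same holds with $3$ replaced by a prime $\ell\ge5$, and a constant depending also
on $\ell$, provided that $\bigl(\frac{1-24n_0}{\ell}\bigr)=1$ in case $\ell\mid t$.
\end{Thm}

Taking for $r$ the most frequent residue gives the following.

\begin{Cor}
For every large $X$, at least two of the three residue classes modulo $3$ contain
$p(n)$ for $\gg X^{8/13}/\log X$ integers $n\le X$.
\end{Cor}

We record two further cases of Theorem \ref{Thm:main}. Let $p_\kappa(n)$ count the
partitions of $n$ in $\kappa$ colors, and let $\mathbf t(n)$ be Zagier's trace of
the singular moduli of discriminant $-n$, see \cite{Zagier}.

\begin{Cor}\label{Cor:other}
Let $\ell$ be an odd prime and $\kappa\ge1$ an odd integer. There are
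$\gg_{\kappa,\ell}X^{8/13}/\log X$ integers $n\le X$ with $\ell\nmid p_\kappa(n)$.
There are $\gg_\ell X^{8/13}/\log X$ integers $n\le X$ such that $\ell$ splits in
$\Q(\sqrt{-n})$ and $\ell\nmid\mathbf t(n)$.
\end{Cor}

\begin{Rem}
These bounds fall short of the expected order of magnitude $X$. They also do not
show that $3\mid p(n)$ infinitely often, as Newman's conjecture \cite{Newman}
predicts.
\end{Rem}

\subsection{Outline}
We cut out of $f$ the terms in one residue class $B$ modulo $p^2M$, where $p$ is a
large prime, $p\,\|\,B$, and $M$ is a power of $\ell$. The level of the resulting
form involves only $p^3$ instead of $p^4$, and this saving replaces the missing
operator $T_p$. The price is a pole of average order about $p^2$, which the congruence
condition modulo $M$ reduces to $p^2/M$.

Several ideas are borrowed. The use of residue classes modulo a high power of the
characteristic, together with a norm in which only a few factors have a pole, is due
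to Wang \cite[Lemma 2.2 and Proposition 3.1]{Wang2}. He treats polynomials in
$1/\eta(24z)$ modulo $2$ by means of theta identities. We need a version that is
uniform in the level, and we prove it by combining the norm argument of Sturm
\cite{Sturm} with the trace argument of Serre \cite[\S3]{Serre73}. As in Radu
\cite{Radu}, a theorem of Deligne and Rapoport carries non-vanishing from one cusp
to another. Looking for non-zero coefficients at multiples of $p$ and then summing
over $p$ goes back to Kohnen and Ono \cite{KO}.

Section \ref{Sec:pre} collects the facts we need on expansions at cusps. Section
\ref{Sec:Sturm} contains the Sturm-type inequality. Theorem \ref{Thm:main} is proved
in Section \ref{Sec:main}, and its applications in Section \ref{Sec:app}. We close
with some questions in Section \ref{Sec:outlook}.

\section{Modular preamble}\label{Sec:pre}

In this section $f\in\M_k(N)$ and $\ell^\alpha\,\|\,N$. We put
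$T^y=\left(\begin{smallmatrix}1&y\\0&1\end{smallmatrix}\right)$. We have
$h|(\gamma\gamma')=\pm(h|\gamma)|\gamma'$, with the plus sign if one of the two
matrices is a translation $T^y$. For $\gamma\in\Gamma_0(4)$ we have
\begin{equation}\label{eq:theta}
\theta|\gamma=\Bigl(\frac cd\Bigr)\varepsilon_d^{-1}\,\theta,
\end{equation}
where $\varepsilon_d$ is $1$ or $i$ according as $d\equiv1$ or $3\pmod4$, see
\cite{Shimura}. For $c\ne0$ the map $d\mapsto\bigl(\frac cd\bigr)$ is the character
of $\Q(\sqrt c)$. It therefore depends only on $d$ modulo $8$ and modulo the odd
primes dividing $c$. Note that $f|\gamma=\pm f$ for $\gamma\in\Gamma_1(N)$.

\subsection{Valuation and order}
Let $h=\sum_\nu\widehat h(\nu)q^\nu$ be a Laurent series in some root of $q$, whose
coefficients lie in a number field and have valuations bounded below. We put
\[
v(h)=\min_\nu v(\widehat h(\nu)),
\]
and, in case $v(h)\ge0$,
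\[
\ord h=\min\{\nu:v(\widehat h(\nu))=0\}\in\Q\cup\{\infty\}.
\]
Thus $\ord h$ is the order of the \emph{reduction} of $h$. Both $v$ and $\ord$ are
additive on products.

\begin{CThm}[{Deligne and Rapoport \cite[VII.3, in particular Corollaire 3.12]{DR}}]
\label{CT:DR}
Let $h$ be a holomorphic modular form of integral weight on $\Gamma(N)$ with
coefficients in $\Q(e(1/N))$. For every $\gamma\in\SL_2(\Z)$, the coefficients of
$h|\gamma$ lie in the same field and have bounded denominators. If
$\gamma\in\Gamma_0(\ell^\alpha)$, then $v(h|\gamma)=v(h)$.
\end{CThm}

\begin{Lem}\label{Lem:DR}
For every $\gamma\in\SL_2(\Z)$, the coefficients of $f|\gamma$ lie in a number field
and have valuations bounded below. If $\gamma\in\Gamma_0(\ell^\alpha)$, then
$v(f|\gamma)=v(f)$.
\end{Lem}

\begin{proof}
We first extend Classical Theorem \ref{CT:DR} to any number field of coefficients.
The forms of a given integral weight on $\Gamma(N)$ have a basis $h_i$ defined over
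$\Q(e(1/N))$. We may choose it with $v(h_i)=0$ and with linearly independent
reductions. Then $h=\sum x_ih_i$ has $v(h)=\min v(x_i)$. Hence $v(h|\gamma)\ge v(h)$
for $\gamma\in\Gamma_0(\ell^\alpha)$, and equality follows on using $\gamma^{-1}$.

Now take $h=f\theta\Delta^s$, where $\Delta=\eta^{24}$ and $s$ is large. As $\ell$ is
odd, each expansion $(\theta\Delta^s)|\gamma$ is $v$-integral with a unit as leading
coefficient. Dividing by it does not change $v$.
\end{proof}

\begin{Rem}\label{Rem:rep}
Up to sign, $f|\gamma$ depends only on $\gamma$ modulo $N$, so we may always assume
that $c>0$. Suppose that $\gamma\in\Gamma_0(\ell^\alpha)$, that $\Lambda$ is a power
of $\ell$, and that $(t,N\ell)=1$. Since $\SL_2(\Z)$ maps onto every $\SL_2(\Z/n\Z)$,
we may in addition arrange that $\Lambda\mid c$, and either that $t\mid c$ or that
$(c,t)=1$, as we please. In particular, Definition \ref{Def:pole} does not depend on
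the choice of $N$.
\end{Rem}

\subsection{Translations}
Let $\gamma\in\SL_2(\Z)$ with $c>0$, and let $y\in Q^{-1}\Z$ for an integer $Q\ge1$.
Write $a/c+y=a'/c'$ in lowest terms with $c'>0$, and choose $\gamma'\in\SL_2(\Z)$
with first column $(a',c')$. Comparing first columns gives
\[
T^y\gamma=\gamma'\begin{pmatrix}\tau&*\\0&\tau^{-1}\end{pmatrix},
\qquad \tau=\frac c{c'}.
\]
Consequently there is $\xi\in\Q$ such that
\begin{equation}\label{eq:translate}
f(z+y)|\gamma=\tau^k\,(f|\gamma')(\tau^2z+\xi).
\end{equation}
For a prime $\pi$, with $v_\pi$ the $\pi$-adic valuation, the ultrametric inequality
gives
\begin{equation}\label{eq:tau}
-v_\pi(Q)\le v_\pi(\tau)\le\min\{v_\pi(c),v_\pi(Q)\},
\qquad v_\pi(\tau)=0\ \text{ if }\ v_\pi(c)>v_\pi(Q).
\end{equation}

\subsection{Sections}
For integers $B$ and $Q\ge1$, we define the \emph{section}
\begin{equation}\label{eq:section}
f_{B,Q}(z)=\sum_{n\equiv B\ (\mathrm{mod}\ Q)}\widehat f(n)q^n
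=\frac1Q\sum_{u\ \mathrm{mod}\ Q}e\Bigl(-\frac{Bu}Q\Bigr)f\Bigl(z+\frac uQ\Bigr).
\end{equation}
For $m=Q$, the next lemma is the usual twisting formula,
cf.~\cite[Lemma 3.6]{Shimura}. We shall also need it with $m<Q$.

\begin{Lem}\label{Lem:twist}
Let $m$ be a divisor of $Q$ that is divisible by every prime factor of $Q$, and
suppose that $Q\mid Bm$. Then
\[
f_{B,Q}|\gamma=(f|\gamma)_{a^2B,\,Q}\qquad\text{for all }\gamma\in\Gamma_0(NQm).
\]
In particular, $f_{B,Q}\in\M_k(NQm)$.
\end{Lem}

\begin{proof}
As $\Gamma_0(N)$ normalizes $\Gamma_1(N)$, the series $f|\gamma$ has integral
exponents. The case $c=0$ is trivial, so let $c\ne0$ and put $w=c/Q$. The integer $w$
is divisible by $Nm$, hence by $8$ and by every prime factor of $c$.

For each integer $u$, the number $a+wu$ is prime to $Q$. Choose $u'$ with
$(a+wu)u'\equiv du\pmod Q$. Then
\[
\gamma_u:=T^{u/Q}\gamma\,T^{-u'/Q}
=\begin{pmatrix}a+wu&b+\bigl(du-(a+wu)u'\bigr)/Q\\ c&d-wu'\end{pmatrix}
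\]
lies in $\Gamma_0(N)$. It has the same lower left entry as $\gamma$, and the same
diagonal modulo $w$. Hence $\gamma_u\gamma^{-1}\in\Gamma_1(N)$, and
$\theta|\gamma_u=\theta|\gamma$ by \eqref{eq:theta}. It follows that
$f|\gamma_u=f|\gamma$, that is,
\[
f(z+u/Q)|\gamma=(f|\gamma)(z+u'/Q).
\]

The congruence defining $u'$ can be written as $(d-wu')u\equiv au'\pmod Q$. So
$u\mapsto u'$ permutes the classes modulo $Q$, and $u\equiv a^2u'\pmod m$. Since
$Q\mid Bm$, we have $e(-Bu/Q)=e(-a^2Bu'/Q)$. Substituting in \eqref{eq:section}
proves the formula. The last assertion follows on taking $\gamma\in\Gamma_1(NQm)$.
\end{proof}

Taking a section to a modulus prime to $N\ell$ never removes a pole.

\begin{Lem}\label{Lem:pole}
Suppose that $f$ has a pole modulo $\ell$, and put
\[
\nu_0=\min\{\ord(f|\gamma):\gamma\in\Gamma_0(\ell^\alpha)\}<0.
\]
Let $(t,N\ell)=1$, let $B\in\Z$, and let $\Lambda\ge\ell^\alpha$ be a power of $\ell$.
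Then there is $\gamma\in\Gamma_0(\Lambda)$ with $\ord(f_{B,t}|\gamma)=t^2\nu_0$.
\end{Lem}

\begin{proof}
By Remark \ref{Rem:rep}, the minimum is attained at a matrix with first column
$(a_0,c_0)$, where $c_0>0$, $\Lambda\mid c_0$ and $(c_0,t)=1$. Choose $\gamma$ with
$a/c=a_0/c_0-1/t$ and $c=tc_0$.

The fraction $a/c+u/t$ has denominator $c/\tau$, where $\tau=(u-1,t)$. This
denominator is a multiple of $\Lambda$, and $\tau$ is prime to $\ell$. By
\eqref{eq:translate} and Lemma \ref{Lem:DR}, the series $f(z+u/t)|\gamma$ is
$v$-integral and has order at least $\tau^2\nu_0$. For $u=1$ its order is exactly
$t^2\nu_0$. For $u\not\equiv1\pmod t$ we have $\tau^2\nu_0>t^2\nu_0$. The result now
follows from \eqref{eq:section}.
\end{proof}

\section{A Sturm-type inequality}\label{Sec:Sturm}

The valence formula involves all cusps. The following inequality involves only those
whose denominator is divisible by the full $\ell$-part of the level. At the other
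cusps we need a bound for the denominators of the coefficients, but none for the
orders of the poles.

\begin{Prop}\label{Prop:Sturm}
Let $G\in\M_k(L)$ with $v(G)=0$, and let $\Lambda$ be the largest power of $\ell$
dividing $L$. Suppose that $A\ge1$ is an integer such that
\begin{equation}\label{eq:denom}
v(G|\gamma)\ge-A\,v\bigl(\Lambda/(c,\Lambda)\bigr)
\qquad\text{for all }\gamma\in\SL_2(\Z).
\end{equation}
Then the mean value of $\ord(G|\gamma)$ over
$\gamma\in\Gamma_1(L)\backslash\Gamma_0(\Lambda)$ is at most $k/12+A(\Lambda-1)$.
\end{Prop}

\begin{proof}
The function $E(z)=\Delta(z)/\Delta(\Lambda z)$ is invariant under
$\Gamma_0(\Lambda)$, and it has $v(E)=0$ and $\ord E=1-\Lambda$. Let
$\gamma\in\SL_2(\Z)$ and $g=(c,\Lambda)$. Then
\[
\begin{pmatrix}\Lambda&0\\0&1\end{pmatrix}\gamma\in
\SL_2(\Z)\begin{pmatrix}g&*\\0&\Lambda/g\end{pmatrix},
\]
so that $\Delta(\Lambda z)|\gamma=(g/\Lambda)^{12}\Delta(g^2z/\Lambda+\xi)$ for some
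$\xi\in\Q$. Hence $v(E|\gamma)=12\,v(\Lambda/g)$.

Put
\[
H=G^{24}\Delta^{-2k}E^{24A}.
\]
This is a modular function on $\Gamma_1(L)$ without poles in $\mathbb H$. By Lemma
\ref{Lem:DR} we have $v(H|\gamma)=0$ for $\gamma\in\Gamma_0(\Lambda)$. By
\eqref{eq:denom} we have $v(H|\gamma)>0$ for every other $\gamma\in\SL_2(\Z)$.
Therefore the norm
\[
\Phi=\prod_{\gamma\in\Gamma_1(L)\backslash\Gamma_0(\Lambda)}H|\gamma,
\]
which is invariant under $\Gamma_0(\Lambda)$, satisfies $v(\Phi)=0$, and
$v(\Phi|\sigma)>0$ for $\sigma\notin\Gamma_0(\Lambda)$.

It follows that the trace
\[
\sum_{\sigma\in\Gamma_0(\Lambda)\backslash\SL_2(\Z)}\Phi|\sigma
\]
is $v$-integral and has the same reduction as $\Phi$. This trace is a polynomial in
the modular invariant $j=q^{-1}+744+\cdots$, necessarily with $v$-integral
coefficients. So the reduction of $\Phi$ is a non-zero polynomial in the reduction of
$j$, and $\ord\Phi\le0$. On the other hand,
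\[
\ord\Phi=\sum_{\gamma\in\Gamma_1(L)\backslash\Gamma_0(\Lambda)}
\bigl(24\ord(G|\gamma)-2k-24A(\Lambda-1)\bigr).\qedhere
\]
\end{proof}

\section{Sections modulo $p^2M$ and proof of Theorem \ref{Thm:main}}
\label{Sec:main}

Let $f\in\M_k(N)$ have a pole modulo $\ell$, with $\ell^\alpha\,\|\,N$ and $\nu_0$ as
in Lemma \ref{Lem:pole}. All constants in this section depend only on $f$, $N$ and
$v$. Let $p\nmid N\ell$ be a prime and $M=\ell^\mu$ with $\mu\ge1$. We put
\[
Q=p^2M,\qquad L=Np^3M^2,\qquad\Lambda=\ell^\alpha M^2,
\]
and consider
\[
G=f_{B,Q},\qquad\text{where }p\,\|\,B.
\]
Lemma \ref{Lem:twist} applies with $m=pM$. It shows that $G\in\M_k(L)$, and that
\begin{equation}\label{eq:diamond}
G|\gamma=\pm f_{a^2B,\,Q}\qquad\text{for }\gamma\in\Gamma_0(L)\cap\Gamma_1(N).
\end{equation}
Note that $\Lambda$ is the largest power of $\ell$ dividing $L$.

\subsection{The denominators}

\begin{Lem}\label{Lem:denom}
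The form $G$ satisfies \eqref{eq:denom} with an integer $A$ independent of $p$, $M$
and $B$.
\end{Lem}

\begin{proof}
We may assume that $c>0$. Let $\ell^i\,\|\,c$. If $\Lambda\mid c$, Lemma
\ref{Lem:DR} gives $v(G|\gamma)\ge0$. So suppose that
\[
s:=v\bigl(\Lambda/(c,\Lambda)\bigr)=\alpha+2\mu-i\ge1.
\]

First let $s\ge\mu$. Choose $A_0\ge0$ with $v(f|\gamma')\ge-A_0$ for all
$\gamma'\in\SL_2(\Z)$. By \eqref{eq:translate}, \eqref{eq:tau} and
\eqref{eq:section},
\[
v(G|\gamma)\ge-\mu-|k|\mu-A_0\ge-(1+|k|+A_0)s.
\]

Now let $s<\mu$, so that $i>\mu$. Put $M'=\ell^{\mu-\lceil s/2\rceil}$ and
$G'=f_{B,\,p^2M'}$. Then
\[
G(z)=\frac{M'}M\sum_{0\le u<M/M'}e\Bigl(-\frac{Bu}M\Bigr)G'\Bigl(z+\frac uM\Bigr).
\]
By Lemma \ref{Lem:twist}, the form $G'$ has level $Np^3M'^2$. The $\ell$-part of this
level divides $\ell^{\alpha+2\mu-s}=\ell^i$. We apply \eqref{eq:translate} to $G'$
with $y=u/M$. Since $i>\mu$, we have $\tau=1$ and $c'=c$ by \eqref{eq:tau}. Lemma
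\ref{Lem:DR} then shows that $G'(z+u/M)|\gamma$ is $v$-integral. Hence
$v(G|\gamma)\ge-\lceil s/2\rceil\ge-s$.
\end{proof}

\subsection{The exponents}
Congruences modulo $M$ between rational numbers are understood in the local ring
$\Z_{(\ell)}$.

\begin{Lem}\label{Lem:support}
Let $\gamma\in\Gamma_0(\Lambda)$. Every exponent $\nu$ occurring in $G|\gamma$
satisfies $\nu\equiv a^2B\pmod M$.
\end{Lem}

\begin{proof}
Put $y=Np^3/(\ell^\alpha M)$. Then $cy$ is a multiple of $Np^3M$, and $cy^2$ is an
integer. Therefore
\[
\delta:=\gamma T^y\gamma^{-1}T^{-a^2y}
=\begin{pmatrix}1-acy&a^3cy^2\\-c^2y&1+acy+a^2c^2y^2\end{pmatrix}
\]
lies in $\Gamma_0(L)$, and its diagonal entries are $1$ modulo $NQ$. By
\eqref{eq:diamond}, $G|\delta=\pm G$.

As $My\in\Z$, we also have $G(z+a^2y)=e(a^2By)G(z)$. The identity
$\gamma T^y=\delta T^{a^2y}\gamma$ now gives
\[
(G|\gamma)(z+y)=\pm e(a^2By)\,(G|\gamma)(z).
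\]
Thus $2(\nu-a^2B)y\in\Z$. Since $v(2y)=-\mu$, this is the assertion.
\end{proof}

\subsection{The choice of the residue class}

\begin{Lem}\label{Lem:choice}
There is $B\equiv p\pmod{p^2}$ for which $v(G)=0$ and $(B,M)\le D:=\ell^{v(\nu_0)}$.
\end{Lem}

\begin{proof}
By Lemma \ref{Lem:pole} there is $\gamma\in\Gamma_0(\Lambda)$ such that the
coefficient of $q^{p^4\nu_0}$ in $f_{p,\,p^2}|\gamma$ is a unit. The section
$f_{p,\,p^2}$ is the sum of the $f_{B,Q}$ over the classes $B$ modulo $Q$ with
$B\equiv p\pmod{p^2}$. Each $f_{B,Q}|\gamma$ is $v$-integral by Lemma \ref{Lem:DR},
so in one of them that coefficient is a unit.

For this $B$, Lemma \ref{Lem:DR} gives $v(G)=v(G|\gamma)=0$. Lemma
\ref{Lem:support} gives $a^2B\equiv p^4\nu_0\pmod M$, and therefore $(B,M)\le D$.
\end{proof}

We fix such a $B$. As $\ell$ is odd, for every $\nu$ we have
\begin{equation}\label{eq:roots}
\#\{a\in(\Z/M\Z)^*:a^2B\equiv\nu\ (\mathrm{mod}\ M)\}\le2D.
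\end{equation}

\subsection{The poles}
Let $\gamma$ be uniformly distributed on the image of $\Gamma_0(\Lambda)$ in
$\SL_2(\Z/L\Z)$, and write $\mathbb E$ for the expectation. Then
$\mathbb E\ord(G|\gamma)$ is the mean value in Proposition \ref{Prop:Sturm}.

By the Chinese remainder theorem, the reductions of $\gamma$ modulo $\Lambda$ and
modulo $p^3$ are independent. The entry $a$ is uniformly distributed among the units
modulo $\Lambda$. For $1\le i\le3$, the probability that $p^i\mid c$ is
$1/(p^{i-1}(p+1))<p^{-i}$.

\begin{Lem}\label{Lem:mass}
We have $\mathbb E\max\{0,-\ord(G|\gamma)\}\ll p^2/M$.
\end{Lem}

\begin{proof}
Let $\mathcal N$ be the finite set of negative exponents occurring in the series
$f|\gamma'$ with $\gamma'\in\SL_2(\Z)$. Take $\gamma\in\Gamma_0(\Lambda)$ with $c>0$,
and expand $G|\gamma$ by means of \eqref{eq:section} and \eqref{eq:translate}. Since
$M^2\mid c$, it follows from \eqref{eq:tau} that each $\tau$ is a power of $p$ with
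$p^{-2}\le\tau\le(c,p^2)$. Hence every negative exponent of $G|\gamma$ is
$O\bigl((c,p^2)^2\bigr)$ in absolute value, and it belongs to the set
\[
\{p^{2i}\nu:\ |i|\le2,\ \nu\in\mathcal N\},
\]
which does not depend on $\gamma$.

By Lemma \ref{Lem:support} and \eqref{eq:roots}, a negative exponent can occur only
if $a$ lies in a fixed set of at most $10D|\mathcal N|$ classes modulo $M$. This
event has probability $O(1/M)$ and is independent of $c$ modulo $p^2$. The
expectation in question is therefore
\[
\ll\frac1M\,\mathbb E\,(c,p^2)^2
\le\frac1M\Bigl(1+\frac{p^2}p+\frac{p^4}{p^2}\Bigr)\ll\frac{p^2}M.\qedhere
\]
\end{proof}

\subsection{Non-zero coefficients at multiples of $p$}

\begin{Prop}\label{Prop:p}
There is a constant $C_1$ with the following property. For every sufficiently large
prime $p$ and every power $M>1$ of $\ell$, there are $\gg pM$ integers $n$ with
\[
1\le n\le C_1p^3\Bigl(M^2+\frac{p^2}M\Bigr),\qquad p\,\|\,n,\qquad
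v(\widehat f(n))=0.
\]
\end{Prop}

\begin{proof}
Lemmas \ref{Lem:denom} and \ref{Lem:choice} allow us to apply Proposition
\ref{Prop:Sturm}, which gives $\mathbb E\ord(G|\gamma)\le k/12+A\Lambda$. Together
with Lemma \ref{Lem:mass}, this yields
\begin{equation}\label{eq:positive}
\mathbb E\max\{0,\ord(G|\gamma)\}\ll M^2+\frac{p^2}M.
\end{equation}

The group
\[
\Gamma_0(L)\cap\Gamma_1(N)=\Gamma_0(\Lambda)\cap\Gamma_0(p^3)\cap\Gamma_1(N)
\]
has index $O(p^3)$ in $\Gamma_0(\Lambda)$. On it, $a$ is uniformly distributed in
\[
\mathcal U=\{a\in(\Z/L\Z)^*:a\equiv1\ (\mathrm{mod}\ N)\}.
\]
By \eqref{eq:diamond}, on this group $\ord(G|\gamma)$ equals
\[
n(a):=\min\{n\equiv a^2B\ (\mathrm{mod}\ Q):v(\widehat f(n))=0\}.
\]
This number is finite by Lemma \ref{Lem:DR}. We have $p\,\|\,n(a)$, so $n(a)>0$ once
$p$ exceeds the order of the pole of $f$ at infinity.

By \eqref{eq:positive}, the mean of $n(a)$ over $\mathcal U$ is
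$\ll p^3(M^2+p^2/M)$. For a suitable $C_1$, at least half of the $a\in\mathcal U$
therefore satisfy $n(a)\le C_1p^3(M^2+p^2/M)$.

It remains to count distinct values. The value $n(a)$ determines $a^2B$ modulo
$p^2M$. This leaves at most two possibilities for $a$ modulo $p$ and, by
\eqref{eq:roots}, at most $2D$ modulo $M$. The image of $\mathcal U$ in $(\Z/pM\Z)^*$
has at least $\varphi(pM)/N\gg pM$ elements. So each value is taken on a proportion
$O(1/(pM))$ of $\mathcal U$, and the proposition follows.
\end{proof}

\subsection{The proof of Theorem \ref{Thm:main}}

\begin{proof}
Put $C_2=8(\ell^2+4)C_1$ and $P=(X/C_2)^{3/13}$. Let $M$ be the power of $\ell$ with
$P^{2/3}<M\le\ell P^{2/3}$. For every prime $P<p\le2P$ we have
\[
C_1p^3\Bigl(M^2+\frac{p^2}M\Bigr)\le C_2P^{13/3}=X.
\]
By Proposition \ref{Prop:p}, each of these $\gg P/\log P$ primes divides
$\gg P^{5/3}$ of the integers counted by $S_f(X)$. For large $X$ we have $X<P^5$, so
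an integer $1\le n\le X$ has at most four prime factors exceeding $P$. We conclude
that
\[
S_f(X)\gg\frac{P^{8/3}}{\log P}\gg\frac{X^{8/13}}{\log X}.\qedhere
\]
\end{proof}

\begin{Rem}
Both parts of the modulus are needed. With $p$ fixed, Proposition \ref{Prop:p} gives
only $S_f(X)\gg X^{1/2}$. With $M$ fixed, it gives only the exponent $2/5$.
\end{Rem}

\section{Arithmetic progressions and proof of Theorem \ref{Thm:partition}}
\label{Sec:app}

Let $f=1/\eta(24z)$. This form has weight $-1/2$ and a quadratic character on
$\Gamma_0(576)$, see \cite[Corollary 1.62]{OnoBook}. Thus $f\in\M_{-1/2}(576)$, and
$f|\gamma$ is a root of unity times $f$ for $\gamma\in\Gamma_0(576)$. We treat all odd
primes $\ell$ together. Put $B=24n_0-1$ and
\[
g=f_{B,\,24t}=\sum_{n\equiv n_0\ (\mathrm{mod}\ t)}p(n)q^{24n-1}.
\]
By Lemma \ref{Lem:twist}, $g\in\M_{-1/2}(N)$ with $N=576(24t)^2$.

\subsection{A pole for every progression}

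\begin{Lem}\label{Lem:AP}
Under the hypotheses of Theorem \ref{Thm:partition}, the form $g$ has a pole modulo
$\ell$.
\end{Lem}

\begin{proof}
Write $24t=t_1t_2$, where the prime factors of $t_1$ divide $6\ell$ and
$(t_2,6\ell)=1$. We have $-B\equiv1\pmod{24}$. If $\ell\ge5$ divides $t$, then $-B$
is a non-zero square modulo $\ell$ by hypothesis. By Hensel's lemma there is thus an
integer $a$ prime to $t_1$ with $a^2B\equiv-1\pmod{t_1}$.

Choose $\gamma\in\Gamma_0(576t_1^2)$ with upper left entry $a$. By Lemma
\ref{Lem:twist} with $Q=m=t_1$, the series $f_{B,t_1}|\gamma$ is a root of unity
times $f_{-1,t_1}=q^{-1}+\cdots$. So $f_{B,t_1}\in\M_{-1/2}(576t_1^2)$ has a pole
modulo $\ell$. By Lemma \ref{Lem:pole}, so does $g=(f_{B,t_1})_{B,t_2}$.
\end{proof}

\subsection{The proof of Theorem \ref{Thm:partition}}

\begin{proof}
Let $\rho\equiv1\pmod{N\ell}$ be a prime, to be fixed in a moment. The series
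\[
U_\rho g=\sum_s\widehat g(\rho s)q^s
=\frac1\rho\sum_{u\ \mathrm{mod}\ \rho}g\Bigl(\frac{z+u}\rho\Bigr)
\]
lies in $\M_{-1/2}(N\rho)$. This is the standard action of $U_\rho$, applied to the
components of $g$ with a character, cf.~\cite[Proposition 1.5]{Shimura}. We claim
that $h=g-U_\rho g$ has a pole modulo $\ell$ if $\rho$ is large.

Let $\ell^\alpha\,\|\,N$. By Lemma \ref{Lem:AP} and Remark \ref{Rem:rep} there is
$\gamma$ with $\ell^\alpha\rho\mid c$ and $\ord(g|\gamma)=\nu_0<0$, where $\nu_0$
does not depend on $\rho$. The matrix
$\left(\begin{smallmatrix}1&u\\0&\rho\end{smallmatrix}\right)\gamma$ has the
primitive first column $(a+uc,\rho c)$, so it lies in
$\SL_2(\Z)\left(\begin{smallmatrix}1&*\\0&\rho\end{smallmatrix}\right)$. Every
exponent of $(U_\rho g)|\gamma$ is therefore $1/\rho$ times an exponent of $g$ at
some cusp. For $\rho$ large enough, all of these exceed $\nu_0$. Then $h|\gamma$ has
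a unit coefficient at $q^{\nu_0}$, which proves the claim. We fix such a $\rho$.

By Theorem \ref{Thm:main}, there are $\gg X^{8/13}/\log X$ integers
$1\le s\le X/\rho$ with $\widehat g(s)\not\equiv\widehat g(\rho s)\pmod\ell$. As
$\rho\equiv1\pmod{24t}$, each of them satisfies $s\equiv\rho s\equiv B\pmod{24t}$.
Hence
\[
n=\frac{s+1}{24}\qquad\text{and}\qquad n'=\frac{\rho s+1}{24}
\]
are integers up to $X$ in the class $n_0$ modulo $t$, and
$p(n)\not\equiv p(n')\pmod\ell$. At least one of these two values is not congruent to
$r$. Since an integer occurs as $n$ or $n'$ for at most two values of $s$, the
theorem follows.
\end{proof}

\subsection{The proof of Corollary \ref{Cor:other}}

\begin{proof}
For the first assertion, apply Theorem \ref{Thm:main} to
\[
\eta(24z)^{-\kappa}=\sum_{n\ge0}p_\kappa(n)q^{24n-\kappa}=q^{-\kappa}+\cdots.
\]
For the second, we use Zagier's theorem \cite[Theorem 1]{Zagier} that
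\[
q^{-1}-2-\sum_{\substack{n>0\\ n\equiv0,3\ (\mathrm{mod}\ 4)}}\mathbf t(n)q^n
\]
is a weakly holomorphic form of weight $3/2$ on $\Gamma_0(4)$ with integer
coefficients. Its section over the class $-1$ modulo $\ell$ belongs to
$\M_{3/2}(8\ell^2)$ by Lemma \ref{Lem:twist}. This section contains the term
$q^{-1}$, so Theorem \ref{Thm:main} applies to it. Finally, $\ell$ splits in
$\Q(\sqrt{-n})$ whenever $n\equiv-1\pmod\ell$.
\end{proof}

\section{Outlook}\label{Sec:outlook}

\subsection{Regarding the exponent}
The number $8/13$ comes from balancing the two terms in Proposition \ref{Prop:p}. The
term $M^2$ goes back to Proposition \ref{Prop:Sturm}, where it cannot be lowered in
general: the first exponents of the non-zero sections of $\theta$ modulo $M$ have
average size $\asymp M^2$. The term $p^2/M$ is the contribution of the poles, and we
do not know whether it can be avoided.

\subsection{Some open questions}
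\begin{itemize}
\item Does Proposition \ref{Prop:p} hold without the term $p^2/M$?
\item Can one name a single residue $r$ and prove that $p(n)\equiv r\pmod3$ for
$\gg X^{1/2+\delta}$ integers $n\le X$, for some $\delta>0$?
\item Is $S_f(X)=X^{1-o(1)}$ for every $f$ with a pole modulo $\ell$?
\end{itemize}

\end{document}
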